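\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{cite}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\av}[1]{\left\langle#1\right\rangle}
\newcommand{\Real}{\mathbb R}
\newcommand{\Nu}{\mathrm{Nu}}
\newcommand{\Pe}{\mathrm{Pe}}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}
\title{A logarithmic friction law for the Navier--Stokes equations at a no-slip wall}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the friction exerted by a no-slip wall as the viscosity $\nu$ tends to zero. We prove that every stationary axisymmetric solution of the Navier--Stokes equations in a vessel with rotating walls dissipates energy at a rate $O(|\log\nu|^{-2})$. This is the order of the Prandtl--von K\'arm\'an friction law, whereas the previously known bounds are $O(1)$. Nothing is assumed about the size of the solution or the structure of its boundary layer. The same method verifies Kato's condition for all bounded stationary planar flows, and gives the sharp bound on heat transport by stationary planar flows. For bounded time-dependent planar flows we show that the inviscid limit holds if and only if the time derivative of the velocity tends to zero in $L^1$ on Kato's layers.
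\end{abstract}

\section{Introduction}

A wall acts on a viscous fluid through pressure and through tangential friction. The Euler equations retain only the pressure. The central question about the inviscid limit in domains with boundary is whether the friction really disappears with the viscosity.

Bardos, Sz\'ekelyhidi and Wiedemann \cite{bsw} showed that the Euler equations and the energy inequality do not forbid a residual friction. They constructed admissible weak solutions which leave a smooth rotational flow through a turbulent zone growing out of the wall. They also observed that viscosity selects the smooth flow if the data are exactly rotational, because the Navier--Stokes equations then reduce to the heat equation. In general, by Kato's theorem \cite{kato}, convergence to a smooth Euler flow is equivalent to the vanishing of the dissipation in a layer of width $\nu$. This in turn is equivalent to the vanishing of the work done by the friction \cite{bardostiti}. Whether these conditions always hold is open; see \cite{campolinabec} for a recent account.

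They have been verified in situations where the boundary layer can be described. These include data which are analytic near the wall, for a short time \cite{sammartino,maekawa,bnnt}, circular and parallel flows \cite{lmnt}, and stationary flows near a given Prandtl layer \cite{guoiyer}. For the complementary question of which stationary planar Euler flows can arise in the limit, see \cite{gxx}.

Without such a description, the known estimates are of order one. This is so for the dissipation in flows driven by moving walls or by a pressure gradient \cite{doeringconstantin,wang97,kumarTC,kumarpipe}, and for the distance between Navier--Stokes and Euler solutions \cite{vasseuryang}. Experiments indicate instead that friction coefficients decay like $|\log\nu|^{-2}$, in agreement with the law of Prandtl and von K\'arm\'an; see \cite{lathrop} for the flow between rotating cylinders. To our knowledge no bound tending to zero was available for that flow, even among its stationary axisymmetric solutions. These include the Taylor vortices, whose boundary layers have been analysed only formally and numerically \cite{deguchi}.

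We prove the logarithmic law as an upper bound for all stationary axisymmetric flows, in any smooth vessel. We also prove that all bounded stationary planar flows satisfy Kato's condition, whether or not their boundary layers separate. Both results extend to flows which vary slowly on the time scale $\nu$. We do not settle the general time-dependent problem. What we show is that, in these geometries, an anomalous friction must be accompanied by oscillations in time at a frequency of order $1/\nu$.

The mechanism is topological. In a stationary flow with a stream function $\psi$, whatever leaves the wall must either cross streamlines by diffusion or travel along streamlines on which $\psi$ is small. Both routes cost dissipation, and the cost is incurred again at each dyadic distance from the wall. That such an obstruction should exist for heat transport in the plane was suggested by Kumar \cite{kumar3d}, following the work of Tobasco and Doering \cite{td,dt}. We make it quantitative with test functions which are cut off both in the distance to the wall, as in Kato's corrector, and in $\psi$. Multipliers depending on $\psi$ are classical in Prandtl--Batchelor theory \cite{batchelor} and in the study of cellular flows \cite{npr}.

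\section{Statement of the main results}

\subsection{Formulation of the equations}

We consider the Navier--Stokes equations
\begin{equation}\label{ns}
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+f,\qquad \operatorname{div}u=0
\end{equation}
in a domain $\Omega$ with smooth compact boundary and outer normal $n$. Let $d$ be the distance to $\partial\Omega$ and $\Gamma_\delta=\{x\in\Omega:d(x)<\delta\}$. We fix $\delta_0\in(0,1]$ such that normal coordinates are valid in $\Gamma_{\delta_0}$, with Jacobian between $1/2$ and $2$. For a function $g$ on $\Omega\times(0,T)$ we write
\[
\av{g}=\frac1{T|\partial\Omega|}\int_0^T\!\!\int_\Omega g\,dx\,dt,\qquad
\av{g}_\delta=\av{g\,\mathbf 1_{\Gamma_\delta}},
\]
where $|\partial\Omega|$ is the surface measure. For stationary functions the time average plays no role. Norms without a subscript are those of $L^2(\Omega)$. Constants $C$ may depend on $\Omega$ and on the prescribed boundary data. They never depend on $\nu$, $\delta$ or the solution, and they depend on $T$ only where this is stated.

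\subsection{Axisymmetric flows}

Let $(r,\theta,x_3)$ be cylindrical coordinates and $\xi=re_\theta=(-x_2,x_1,0)$. By a \emph{vessel} we mean a bounded smooth domain in $\Real^3$, or in $\Real^2\times(\Real/\ell\mathbb Z)$, which is invariant under rotations about the $x_3$-axis. It may meet the axis. The wall moves with a smooth axisymmetric angular velocity $\beta_0$:
\begin{equation}\label{bc}
u=\beta_0\,\xi\qquad\text{on }\partial\Omega .
\end{equation}
This covers the flows between rotating cylinders and between rotating spheres. Smooth stationary axisymmetric solutions exist for every $\nu>0$ by the Leray--Hopf method \cite{galdi}, and in general they are not unique.

\begin{thm}\label{main}
Let $\Omega$ be a vessel and $f=0$. For small $\nu$, every smooth stationary axisymmetric solution of \eqref{ns}, \eqref{bc} satisfies
\begin{equation}\label{loglaw}
\nu\int_\Omega|\nabla u|^2\,dx\le\frac{C}{|\log\nu|^{2}} .
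\end{equation}
More generally, every smooth axisymmetric solution on $[0,T]$ satisfies, for $256\nu\le\delta\le\delta_0$,
\begin{equation}\label{unsteadylaw}
\nu\av{|\nabla u|^2}\le\frac{C}{\log^2(\delta/\nu)}+C\av{|\partial_tu_\theta|}_\delta+\frac CT\norm{u(0)}^2 .
\end{equation}
\end{thm}

For instance, suppose that $|\partial_tu_\theta|\le\nu^{-1+s}$ near the wall for some $s\in(0,1]$. Taking $\delta=\nu^{1-s/2}$, we see that the logarithmic law holds for the long-time average of the dissipation.

The estimate behind Theorem \ref{main} has two further consequences. The first bounds the friction factor of a curved pipe.

\begin{cor}\label{pipe}
Let $\Omega$ be a vessel whose closure does not meet the axis. Let $u$ be a smooth stationary axisymmetric solution with $u=0$ on $\partial\Omega$, driven by the force $f=G\nabla\theta$ with $G$ constant, and with unit flux through the cross-section. Then $0<G\le C|\log\nu|^{-2}$ for small $\nu$.
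\end{cor}

The second concerns the selection of rotational Euler flows when the data are perturbed, so that the heat equation no longer applies.

\begin{cor}\label{selection}
Let $\Omega$ be a vessel and let $\bar u=\beta(r)\xi$, with $\beta$ smooth on $\overline\Omega$. Let $u$ be a smooth axisymmetric solution of \eqref{ns} on $[0,T]$, with $f=0$ and $u=0$ on $\partial\Omega$. Then, for $256\nu\le\delta\le\delta_0$,
\[
\sup_{t\le T}\norm{u(t)-\bar u}^2\le C\Big(\norm{u(0)-\bar u}^2+\frac1{\log^2(\delta/\nu)}+\av{|\partial_tu_\theta|}_\delta\Big),
\]
where $C$ depends only on $\Omega$, $\beta$ and $T$.
\end{cor}

\subsection{Planar flows}

Now let $\Omega\subset\Real^2$ be a bounded or an exterior domain, and let
\begin{equation}\label{noslip}
u=0\qquad\text{on }\partial\Omega .
\end{equation}
With $\omega=\curl u$, the friction at the wall is $\nu\omega$. We choose units in which the speed is at most one. The next result is local: it does not matter how the flow is driven away from the wall. In particular it applies to the flow past an obstacle.

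\begin{thm}\label{planar}
For every $\gamma\in(0,2)$ there are $s,\nu_0,C>0$ with the following property. Let $\nu\le\nu_0$, and let $u\in H^2(\Gamma_{\delta_0})$ be a stationary solution of \eqref{ns}, \eqref{noslip} with $|u|\le1$ and $|f|\le1$ in $\Gamma_{\delta_0}$. Then
\begin{equation}\label{katoplanar}
\nu\int_{\Gamma_{\nu^{1-s}}}|\nabla u|^2\,dx\le\frac C{|\log\nu|^{\gamma}},
\end{equation}
and for every $w\in C^2(\partial\Omega)$
\begin{equation}\label{friction}
\Big|\int_{\partial\Omega}\nu\omega\,w\Big|\le\frac{C\norm{w}_{C^2}}{|\log\nu|^{\gamma/2}} .
\end{equation}
\end{thm}

The wall solutions of \cite{bsw} solve the Euler equations against compactly supported test fields, but not against all fields tangent to the wall. Limits of stationary flows have no such defect at the boundary.

\begin{cor}\label{limits}
Let $u^\nu\in H^2_{loc}(\overline\Omega)$ be stationary solutions of \eqref{ns}, \eqref{noslip} with a fixed force $f$, and suppose that $|u^\nu|\le1$ and $|f|\le1$ in $\Omega$. Let $R$ be a weak-$*$ limit of $u^\nu\otimes u^\nu$ as $\nu\to0$. Then
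\[
\int_\Omega\big(R:\nabla w+f\cdot w\big)\,dx=0
\]
for every divergence-free $w\in C_c^\infty(\overline\Omega)$ with $w\cdot n=0$ on $\partial\Omega$.
\end{cor}

In a closed container with a regular force, the total dissipation vanishes at an algebraic rate.

\begin{prop}\label{container}
Let $\Omega\subset\Real^2$ be bounded and $\nu\le1$. Let $u$ be a stationary solution of \eqref{ns}, \eqref{noslip} with $|u|\le1$ and $\norm f_{H^1}\le1$. Then $\nu\norm{\nabla u}^2\le C\nu^{1/3}$.
\end{prop}

For time-dependent flows we obtain a version of Kato's theorem in which space derivatives are replaced by the time derivative. Criteria involving only tangential derivatives were found by Temam and Wang \cite{temamwang,wang01}.

\begin{thm}\label{criterion}
Let $\Omega\subset\Real^2$ be bounded, and let $\bar u$ be a smooth solution of the Euler equations on $\overline\Omega\times[0,T]$ with $\bar u\cdot n=0$. Let $u^\nu$ solve \eqref{ns}, \eqref{noslip} with $f=0$ and data $u_0^\nu\in H_0^1(\Omega)$. Assume that $|u^\nu|\le1$, that $u_0^\nu\to\bar u(0)$ in $L^2$, and that $\nu\norm{\nabla u_0^\nu}\to0$. Then the following are equivalent as $\nu\to0$:
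\begin{enumerate}
\item[(i)] $u^\nu\to\bar u$ in $L^\infty(0,T;L^2(\Omega))$;
\item[(ii)] $\nu\int_0^T\norm{\partial_tu^\nu}^2dt\to0$;
\item[(iii)] $\int_0^T\!\int_{\Gamma_{\Lambda\nu}}|\partial_tu^\nu|\,dx\,dt\to0$ for every $\Lambda>0$.
\end{enumerate}
\end{thm}

Thus the inviscid limit holds as soon as the total variation of $t\mapsto u^\nu(x,t)$ is $o(1/\nu)$, uniformly near the wall. No control of space derivatives is needed.

\subsection{Heat transport}

Finally, let $\Omega=(\Real/\ell\mathbb Z)\times(0,1)$, let $u\in H^1_0(\Omega)$ be stationary and divergence-free, and let $\vartheta$ solve
\begin{equation}\label{heat}
u\cdot\nabla\vartheta=\Delta\vartheta,\qquad \vartheta|_{x_2=0}=1,\quad \vartheta|_{x_2=1}=0 .
\end{equation}
Set $\Nu=\ell^{-1}\norm{\nabla\vartheta}^2$ and $\Pe^2=\ell^{-1}\norm{\nabla u}^2$. Tobasco and Doering \cite{td,dt} constructed such flows with $\Nu\ge c\,\Pe^{2/3}(\log\Pe)^{-4/3}$ for large $\Pe$, while the known upper bound was $C\,\Pe^{2/3}$. Kumar \cite{kumar3d} removed the logarithm in three dimensions and conjectured that this is impossible in two. We confirm the conjecture, with the sharp power of the logarithm.

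\begin{thm}\label{transport}
There are absolute constants $C$ and $\Pe_0$ such that
\[
\Nu\le C\,\Pe^{2/3}(\log\Pe)^{-4/3}\qquad\text{whenever }\Pe\ge\Pe_0 .
\]
In particular, every stationary solution of planar Rayleigh--B\'enard convection between no-slip plates, with Rayleigh number $\Ra\ge2$, satisfies
\[
\Nu\le C\,\Ra^{1/2}(\log\Ra)^{-2},
\]
uniformly in the Prandtl number and in the period $\ell$.
\end{thm}

Hence stationary rolls, which are studied numerically in \cite{wgd}, attain neither the scaling $\Ra^{1/2}$ nor Kraichnan's $\Ra^{1/2}(\log\Ra)^{-3/2}$. For stress-free plates the exponent $5/12$ is known \cite{whitehead}, by an enstrophy argument which does not apply at a no-slip wall.

\section{Cut-offs along streamlines}\label{cutoffs}

This section contains the estimate on which the results rest. It makes no use of the equations of motion, and it holds in two and in three dimensions. Throughout,
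\[
256\nu\le\delta\le\delta_0,\qquad L=\log(\delta/\nu),
\]
and $\psi\in L^2(0,T;H^2(\Gamma_\delta))$ is a function with $\psi=0$ and $\nabla\psi=0$ on $\partial\Omega$.

Fix a smooth even function $\eta$ with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. For $0<y\le\delta/4$ and $\epsilon>0$ put
\begin{equation}\label{test}
\chi=\eta(d/y),\qquad \phi=\chi\,\eta(\psi/\epsilon),\qquad F(s)=\int_0^s\eta(\sigma/\epsilon)\,d\sigma .
\end{equation}
Then $\phi=1$ on $\partial\Omega$, $|F|\le2\epsilon$ and $\phi\nabla\psi=\chi\nabla F(\psi)$. All the error terms produced by these functions will be bounded by an expression of the form
\[
\mathcal B(g)=\frac{\nu+\epsilon}{y}\av{|g|}_{2y}
+\frac\nu\epsilon\av{|g|\,|\nabla\psi|\,\mathbf 1_{\{|\psi|<2\epsilon\}}}_{2y}.
\]
In particular,
\begin{equation}\label{errors}
\nu\av{|g|\,|\nabla\phi|}+\av{|g|\,|F(\psi)|\,|\nabla\chi|}\le C\mathcal B(g).
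\end{equation}

We first bound the kinetic energy carried by the streamlines on which $\psi$ is small.

\begin{lem}\label{level}
For $0<s\le\delta/2$ and $\epsilon>0$,
\[
\av{|\nabla\psi|^2\mathbf 1_{\{|\psi|<2\epsilon\}}}_s\le C\epsilon\av{|\nabla^2\psi|}_{2s}.
\]
\end{lem}

\begin{proof}
Let $\tilde\psi=\max(-2\epsilon,\min(\psi,2\epsilon))$ and $\zeta=\eta(d/s)$. The left side is at most
\[
\av{\zeta\,\nabla\tilde\psi\cdot\nabla\psi}=-\av{\tilde\psi\,(\zeta\Delta\psi+\nabla\zeta\cdot\nabla\psi)}
\le C\epsilon\av{|\nabla^2\psi|+s^{-1}|\nabla\psi|}_{2s}.
\]
Since $\nabla\psi$ vanishes on the wall, integration along normals gives $\av{|\nabla\psi|}_{2s}\le Cs\av{|\nabla^2\psi|}_{2s}$.
\end{proof}

The logarithm comes from the freedom to choose $y$.

\begin{prop}\label{key}
Suppose that $A,B>0$ and
\[
\nu\av{|\nabla^2\psi|^2}_\delta\le A,\qquad \nu\av{|g|^2}_\delta\le B .
\]
Then there is $y\in[\sqrt{\nu\delta},\delta/4]$ such that, with $\epsilon=(A/L)^{1/6}\sqrt{\nu y}$,
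\begin{equation}\label{keybound}
\mathcal B(g)\le C\Big(\frac BL\Big)^{1/2}\Big[\Big(\frac AL\Big)^{1/6}+\Big(\frac\nu\delta\Big)^{1/4}\Big].
\end{equation}
\end{prop}

\begin{proof}
For a function $h$ define $[h]_y$ by
\[
[h]_y^2=\av{(d/y)^{1/4}|h|^2}_{4y}.
\]
By Fubini's theorem,
\[
\int_0^{\delta/4}[h]_y^2\,\frac{dy}y\le4^{5/4}\av{|h|^2}_\delta .
\]
The interval $[\sqrt{\nu\delta},\delta/4]$ has measure $L/2-\log4\ge L/4$ with respect to $dy/y$. We apply this with $|h|^2=|\nabla^2\psi|^2/A+|g|^2/B$, and find $y$ in that interval such that
\begin{equation}\label{goodscale}
\nu[\nabla^2\psi]_y^2\le CA/L,\qquad \nu[g]_y^2\le CB/L .
\end{equation}
By the Cauchy--Schwarz inequality, for any $h$ and $s\le4y$,
\begin{equation}\label{L1}
\av{|h|}_s\le\av{(y/d)^{1/4}}_s^{1/2}[h]_y\le Cs^{1/2}(y/s)^{1/8}[h]_y .
\end{equation}
So the first term of $\mathcal B(g)$ is at most $C(\nu+\epsilon)y^{-1/2}[g]_y$.

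For the second term, split $\Gamma_{2y}$ into the shells $\Sigma_j=\{s_j/2\le d<s_j\}$, where $s_j=2^{1-j}y$ and $j\ge0$. Lemma \ref{level} and \eqref{L1} give
\[
\av{|\nabla\psi|^2\mathbf 1_{\{|\psi|<2\epsilon\}}\mathbf 1_{\Sigma_j}}\le C\epsilon\,y^{1/2}\,2^{-3j/8}[\nabla^2\psi]_y .
\]
Also $\av{|g|^2\mathbf 1_{\Sigma_j}}\le2^{j/4}[g]_y^2$. The product of the square roots of these two bounds decays like $2^{-j/16}$, so we can sum over $j$. Altogether
\[
\mathcal B(g)\le C\Big((\nu+\epsilon)y^{-1/2}+\nu\,\epsilon^{-1/2}y^{1/4}[\nabla^2\psi]_y^{1/2}\Big)[g]_y .
\]
By \eqref{goodscale} and the choice of $\epsilon$, the bracket is at most
\[
C\sqrt\nu\,\big((\nu/y)^{1/2}+(A/L)^{1/6}\big).
\]
Since $\nu/y\le(\nu/\delta)^{1/2}$, the second inequality in \eqref{goodscale} yields \eqref{keybound}.
\end{proof}

\section{The Friction Law for Axisymmetric Flows}\label{axi}

Let $\Omega$ be a vessel and let $S(u)$ denote the symmetric gradient. For a smooth axisymmetric function $\beta$ on $\overline\Omega$, the torque weighted by $\beta$ is
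\[
\mathcal T_\beta(t)=2\nu\int_{\partial\Omega}\beta\,\xi\cdot S(u)n .
\]
Let $h$ be any smooth axisymmetric function with $h=\beta$ on $\partial\Omega$. The field $h\xi$ is divergence-free and tangent to the wall. We test \eqref{ns} with it and use that $\nabla\xi$ is antisymmetric. In terms of the angular momentum $m=u\cdot\xi=ru_\theta$, the result is
\begin{equation}\label{torque}
\mathcal T_\beta=\int_\Omega\Big(h\,(\partial_tm-f\cdot\xi)+h\,u\cdot\nabla m+2\nu\,\xi\cdot S(u)\nabla h\Big)dx .
\end{equation}

\begin{prop}\label{torquebound}
Let $u$ be a smooth axisymmetric solution of \eqref{ns}, \eqref{bc} on $[0,T]$, and let $256\nu\le\delta\le\delta_0$. For every $\kappa\in(0,1)$,
\[
\frac1{T|\partial\Omega|}\Big|\int_0^T\mathcal T_\beta\,dt\Big|
\le\kappa\,\nu\av{|\nabla u|^2}+\frac{C_\kappa}{\log^2(\delta/\nu)}+C\av{|\partial_tu_\theta|+|f|}_\delta .
\]
The constants depend only on $\Omega$, $\beta_0$, $\beta$ and, where indicated, on $\kappa$.
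\end{prop}

\begin{proof}
Axisymmetry of $u$ means that $\xi\cdot\nabla u=u\cdot\nabla\xi=e_3\times u$. This has two consequences.

First, $\curl(\xi\times u)=u\cdot\nabla\xi-\xi\cdot\nabla u=0$, and $\xi\times u=0$ on $\partial\Omega$ by \eqref{bc}. Since $\Gamma_{\delta_0}$ retracts onto $\partial\Omega$, there is a smooth function $\psi$ in $\Gamma_{\delta_0}$ with
\[
\nabla\psi=\xi\times u,\qquad \psi=0\ \text{ and }\ \nabla\psi=0\ \text{ on }\partial\Omega .
\]
It is axisymmetric, because $\xi\cdot\nabla\psi=0$. Moreover $|\nabla^2\psi|\le C(|u|+|\nabla u|)$. Put $D=\nu\av{|\nabla u|^2}$. By \eqref{bc} and Poincar\'e's inequality, the hypotheses of Proposition \ref{key} hold for $g=|\nabla u|$ with
\[
A=B=C(D+\nu).
\]
We take $y$ and $\epsilon$ from that proposition, and $\chi,\phi,F$ from \eqref{test}.

Secondly, $|e_3\times u|\le r|\nabla u|$, and therefore $|\nabla m|\le2r|\nabla u|$. Away from the axis define
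\[
W=\nabla\theta\times\nabla m=r^{-2}\,\xi\times\nabla m .
\]
This field is divergence-free and satisfies $|W|\le2|\nabla u|$. Since it is bounded and the axis has codimension two, it is divergence-free in $\Omega$ in the sense of distributions. From $u=r^{-2}(\nabla\psi\times\xi+m\xi)$ and $\xi\cdot\nabla m=0$ we obtain
\[
u\cdot\nabla m=\nabla\psi\cdot W .
\]

Now choose $h=\beta\phi$ in \eqref{torque}. As $F(\psi)$ vanishes on the wall, the convective term equals
\[
\int_\Omega\beta\chi\,\nabla F(\psi)\cdot W\,dx=-\int_\Omega F(\psi)\,\nabla(\beta\chi)\cdot W\,dx .
\]
By \eqref{errors}, the averages of this term and of the viscous term in \eqref{torque} are bounded by $C\mathcal B(|\nabla u|)$. The terms containing $\nabla\beta$ are covered by the first part of $\mathcal B$, because $y\le1$. Hence, by \eqref{keybound},
\[
\frac1{T|\partial\Omega|}\Big|\int_0^T\mathcal T_\beta\,dt\Big|
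\le C\Big(\frac AL\Big)^{2/3}+C\Big(\frac AL\Big)^{1/2}\Big(\frac\nu\delta\Big)^{1/4}+C\av{|\partial_tu_\theta|+|f|}_\delta .
\]
By Young's inequality, the first two terms are at most
\[
\kappa(D+\nu)+C_\kappa\big(L^{-2}+(\nu/\delta)^{1/2}\big).
\]
Finally, $\nu\le(\nu/\delta)^{1/2}=e^{-L/2}\le CL^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Extend $\beta_0$ to a smooth axisymmetric function on $\overline\Omega$. Since $u\cdot n=0$, the energy balance reads
\[
\frac12\frac d{dt}\norm u^2+2\nu\norm{S(u)}^2=\mathcal T_{\beta_0}.
\]
Moreover
\[
2\norm{S(u)}^2-\norm{\nabla u}^2=\int_{\partial\Omega}(u\cdot\nabla u)\cdot n=-\int_{\partial\Omega}(u\cdot\nabla n)\cdot u,
\]
which is bounded in view of \eqref{bc}. Averaging in time gives
\[
\nu\av{|\nabla u|^2}\le\frac1{T|\partial\Omega|}\int_0^T\mathcal T_{\beta_0}\,dt+C\nu+\frac CT\norm{u(0)}^2 .
\]
Proposition \ref{torquebound} with $\kappa=1/2$ now gives \eqref{unsteadylaw}. For a stationary solution we take $\delta=\delta_0$ and let $T\to\infty$, which gives \eqref{loglaw}.
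\end{proof}

\begin{proof}[Proof of Corollary \ref{pipe}]
Unit flux means that $\int_\Omega u\cdot\nabla\theta\,dx=2\pi$. So the energy balance is $\nu\norm{\nabla u}^2=2\pi G$, and $G>0$. Taking $h=1$ in \eqref{torque} gives $\mathcal T_1=-G|\Omega|$. Proposition \ref{torquebound} with $\delta=\sqrt\nu$ yields
\[
G\le C\kappa\,G+C_\kappa|\log\nu|^{-2}+C\sqrt\nu\,G .
\]
The claim follows by taking first $\kappa$ and then $\nu$ small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{selection}]
The field $\bar u$ is tangent to the wall and $\bar u\cdot\nabla\bar u$ is a gradient. We combine the energy balance for $u$ with the equation tested against $\bar u$. For $v=u-\bar u$ this gives
\[
\frac12\frac d{dt}\norm v^2+\nu\norm{\nabla u}^2
=-\int_\Omega v\otimes v:\nabla\bar u\,dx+2\nu\int_\Omega S(u):S(\bar u)\,dx-\mathcal T_\beta .
\]
The first two terms on the right are at most $C\norm v^2+\frac\nu2\norm{\nabla u}^2+C\nu$. We integrate over $[0,t]$ and apply Proposition \ref{torquebound} on that interval with $\kappa=1/2$. The dissipation is absorbed on the left, and Gr\"onwall's inequality concludes the proof.
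\end{proof}

\begin{rem}
The symmetry was used to produce a function $\psi$ which is constant along streamlines. Kumar's flows \cite{kumar3d} show that no kinematic argument of this kind can cover all stationary flows in three dimensions.
\end{rem}

\section{Stationary Planar Flows}\label{plane}

Let $\Omega\subset\Real^2$ and write $a^\perp=(-a_2,a_1)$. By \eqref{noslip}, in $\Gamma_{\delta_0}$ we have $u=\nabla^\perp\psi$ and $\omega=\Delta\psi$, with $\psi=0$ and $\nabla\psi=0$ on the wall. Equation \eqref{ns} takes the form
\[
\partial_tu+\omega u^\perp+\nabla\big(p+\tfrac12|u|^2\big)=\nu\nabla^\perp\omega+f .
\]
We test it with $\nabla^\perp h$, where $h$ has bounded support and is locally constant on $\partial\Omega$, and obtain
\begin{equation}\label{weak}
\nu\int_\Omega\omega\,\Delta h\,dx-\nu\int_{\partial\Omega}\omega\,\partial_nh
=\int_\Omega(f-\partial_tu)\cdot\nabla^\perp h\,dx-\int_\Omega\omega\,u\cdot\nabla h\,dx .
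\end{equation}

Suppose that $|u|\le1$ in $\Gamma_{2s}$, where $2s\le\delta_0$. Then $|\psi|\le d$ there. The identity $\norm{\nabla^2h}=\norm{\Delta h}$ on $H_0^2$, applied to $h=\eta(d/s)\psi$, gives
\begin{equation}\label{cacc}
\av{|\nabla u|^2}_s\le2\av{\omega^2}_{2s}+C/s .
\end{equation}

The next lemma says that the dissipation drops when we pass from one layer to a much thinner one. We include the time derivative for use in Section \ref{timedep}.

\begin{lem}\label{step}
Let $256\nu\le\delta\le\delta_0$ and $L=\log(\delta/\nu)$. Let
\[
u\in L^2(0,T;H^2(\Gamma_\delta))\cap H^1(0,T;L^2(\Gamma_\delta))
\]
solve \eqref{ns}, \eqref{noslip}, with $|u|\le1$ in $\Gamma_\delta$. Suppose that
\[
\nu\av{|\nabla u|^2}_\delta\le A,\qquad(\nu/\delta)^{1/2}\le A/L\le1 .
\]
Then, with $\delta'=\frac12\nu(\delta/\nu)^{1/6}\ge\nu$,
\[
\nu\av{|\nabla u|^2}_{\delta'}\le C\Big(\frac AL\Big)^{2/3}+C\Big(\frac\nu\delta\Big)^{1/6}+C\av{|f|+|\partial_tu|}_\delta .
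\]
\end{lem}

\begin{proof}
Apply Proposition \ref{key} with $g=|\nabla u|$ and $B=A$. By the assumption on $A/L$, the resulting $y$ and $\epsilon$ satisfy
\[
2\delta'=(\nu/\delta)^{1/12}\,\nu\,(\delta/\nu)^{1/4}\le\epsilon\le\sqrt{\nu y}\le y .
\]
Take $h=\chi F(\psi)$ in \eqref{weak}. Then $\partial_nh=0$ on the wall, and $|\nabla h|\le C$. Since $u\cdot\nabla\psi=0$,
\[
|u\cdot\nabla h|=|F(\psi)\,u\cdot\nabla\chi|\le C\epsilon/y .
\]
Furthermore
\[
\Delta h=\phi\,\omega+\chi F''(\psi)|\nabla\psi|^2+2F'(\psi)\nabla\chi\cdot\nabla\psi+F(\psi)\Delta\chi .
\]
As $|\nabla\psi|\le1$, the second term is bounded by $C\epsilon^{-1}|\nabla\psi|\mathbf 1_{\{|\psi|<2\epsilon\}}$. As $\epsilon\le y$, the last two terms are bounded by $C/y$. All the terms are supported in $\Gamma_{2y}$. Hence
\[
\nu\av{\phi\,\omega^2}\le C\mathcal B(|\nabla u|)+C\av{|f|+|\partial_tu|}_\delta .
\]
In $\Gamma_\epsilon$ we have $|\psi|\le\epsilon$ and $d\le y$, so $\phi=1$ there. In particular $\phi=1$ in $\Gamma_{2\delta'}$. The lemma follows from \eqref{keybound} and from \eqref{cacc} with $s=\delta'$.
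\end{proof}

\begin{proof}[Proof of Theorem \ref{planar}]
We first show that the dissipation near the wall is bounded. Let $\zeta=\eta(4d/\delta_0)^2$ and take $h=\zeta\psi$ in \eqref{weak}. On the left,
\[
\int_\Omega\omega\,\Delta h\,dx=\int_\Omega\big(\zeta\omega^2+2\omega\nabla\zeta\cdot\nabla\psi-\nabla\psi\cdot\nabla(\psi\Delta\zeta)\big)dx
\ge\frac12\int_\Omega\zeta\omega^2\,dx-C,
\]
because $|\nabla\zeta|^2\le C\zeta$. On the right, the convective term is $\int\omega\,u\cdot\psi\nabla\zeta$. Here $\omega u^\perp=\operatorname{div}(u\otimes u)-\frac12\nabla|u|^2$, and $\psi\nabla\zeta$ has a bounded gradient. So this term is bounded, after an integration by parts, and so is the force term. With \eqref{cacc} we obtain
\begin{equation}\label{apriori}
\nu\av{|\nabla u|^2}_{\delta_0/8}\le C .
\end{equation}

Say that an exponent $\gamma\ge0$ is \emph{attained} if \eqref{katoplanar} holds for some $s\in(0,\frac12]$, some $C\ge1$ and all small $\nu$. By \eqref{apriori}, the exponent $0$ is attained with $s=\frac12$.

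Suppose that $\gamma$ is attained with a given $s$. For small $\nu$ we may apply Lemma \ref{step} with $\delta=\nu^{1-s}$, $L=s|\log\nu|$ and $A=C|\log\nu|^{-\gamma}$. Then $\delta'\ge\nu^{1-s/7}$ for small $\nu$, and
\[
\nu\av{|\nabla u|^2}_{\delta'}\le C|\log\nu|^{-\frac23(\gamma+1)}+C\nu^{s/6}+C\nu^{1-s}.
\]
Thus $\frac23(\gamma+1)$ is attained. The iterates of $\gamma\mapsto\frac23(\gamma+1)$, starting from $0$, increase to $2$. This proves \eqref{katoplanar}.

For \eqref{friction}, extend $w$ so that it is constant along normals, and take $h=d\,\eta(d/\nu)\,w$ in \eqref{weak}. Then $\partial_nh=-w$ on the wall, $h$ is supported in $\overline{\Gamma_{2\nu}}$, and $|\nabla h|+\nu|\Delta h|\le C\norm w_{C^2}$. Hence
\[
\Big|\int_{\partial\Omega}\nu\omega\,w\Big|\le C\norm w_{C^2}\int_{\Gamma_{2\nu}}(|\omega|+1)\,dx
\le C\norm w_{C^2}\Big[\Big(\nu\int_{\Gamma_{2\nu}}\omega^2\,dx\Big)^{1/2}+\nu\Big],
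\]
and \eqref{katoplanar} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{limits}]
Testing \eqref{ns} with $w$ gives
\[
\int_\Omega\big(u^\nu\otimes u^\nu:\nabla w+f\cdot w\big)dx
=\nu\int_\Omega\omega^\nu\curl w\,dx-\nu\int_{\partial\Omega}\omega^\nu\,w\cdot n^\perp .
\]
The first term on the right equals $-\nu\int_\Omega u^\nu\cdot\nabla^\perp\curl w\,dx$, which is $O(\nu)$. The second tends to zero by \eqref{friction}.
\end{proof}

In a closed container we can cut off in $\psi$ alone. Away from the streamlines of the wall we then use an enstrophy estimate, as was done on the torus by Alexakis and Doering \cite{alexakis}.

\begin{proof}[Proof of Proposition \ref{container}]
By elliptic regularity $u\in H^3(\Omega)$. Let $\psi$ now be a stream function on all of $\Omega$, and let $Z$ be the finite set of its boundary values. Put $\epsilon=\nu^{1/3}$. Choose a smooth $\zeta:\Real\to[0,1]$ which vanishes within distance $\epsilon$ of $Z$, equals $1$ at distance at least $2\epsilon$ from $Z$, and satisfies $|\zeta'|\le C/\epsilon$. We write $\zeta$ for $\zeta(\psi)$ and set
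\[
X=\norm{\zeta\omega},\qquad Y=\norm{\zeta^2\nabla\omega}.
\]

Multiply the equation $u\cdot\nabla\omega=\nu\Delta\omega+\curl f$ by $\zeta^4\omega$ and integrate. The convective term vanishes, and we get
\[
\nu Y^2\le C\nu\epsilon^{-1}XY+CX,\qquad\text{so}\qquad Y\le C\epsilon^{-1}X+C(X/\nu)^{1/2}.
\]
On the other hand,
\[
X^2=-\int_\Omega\nabla\psi\cdot\nabla(\zeta^2\omega)\,dx\le CY+C\epsilon^{-1}X .
\]
Together these give $X\le C\epsilon^{-1}+C\nu^{-1/3}\le C\nu^{-1/3}$.

Let $H(s)=\int_0^s\zeta(\sigma)^2d\sigma$, so that $|H(s)-s|\le C\epsilon$. By \eqref{weak} with $h=H(\psi)$,
\[
\int_\Omega f\cdot\nabla^\perp H(\psi)\,dx=\nu\int_\Omega\omega\,\Delta H(\psi)\,dx\le\nu X^2+C\nu\epsilon^{-1}X\le C\nu^{1/3}.
\]
An integration by parts gives
\[
\int_\Omega f\cdot\nabla^\perp\big(\psi-H(\psi)\big)\,dx\le C\epsilon\big(\norm{\curl f}_{L^1(\Omega)}+\norm f_{L^1(\partial\Omega)}\big)\le C\nu^{1/3}.
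\]
The sum of the two left sides is $\int_\Omega f\cdot u\,dx=\nu\norm{\nabla u}^2$.
\end{proof}

\section{Optimal Heat Transport}

\begin{proof}[Proof of Theorem \ref{transport}]
Here $|\partial\Omega|=2\ell$ and we may take $\delta=\delta_0=\frac12$. The constants in Section \ref{cutoffs} are then absolute. Put
\[
\nu=\Pe^{-2/3},\qquad v=\nu u=\nabla^\perp\psi,
\]
with $\psi$ normalized to vanish on each wall in the adjacent strip. Then $v\cdot\nabla\vartheta=\nu\Delta\vartheta$. The hypotheses of Proposition \ref{key} hold for $g=|\nabla\vartheta|$ with
\[
A=\nu^3\Pe^2=1,\qquad B=\nu\,\Nu .
\]
We use the functions \eqref{test} near the lower wall only, and extend $\chi$ and $\phi$ by zero.

Testing \eqref{heat} with $\vartheta$ shows that $\Nu$ is the mean of $-\partial_2\vartheta$ over the lower wall. Testing with $\phi$ therefore gives
\[
\ell\,\nu\,\Nu=\int_\Omega\big(\nu\nabla\phi\cdot\nabla\vartheta+\chi\nabla^\perp F(\psi)\cdot\nabla\vartheta\big)dx
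=\int_\Omega\big(\nu\nabla\phi-F(\psi)\nabla^\perp\chi\big)\cdot\nabla\vartheta\,dx .
\]
By \eqref{errors} and \eqref{keybound},
\[
B\le C(B/L)^{1/2}\big(L^{-1/6}+\nu^{1/4}\big).
\]
Hence $B\le CL^{-4/3}$ for small $\nu$. Since $L$ is comparable to $\log\Pe$, this is the first assertion.

A stationary solution of the Rayleigh--B\'enard problem satisfies \eqref{heat} and
\[
\mathrm{Pr}^{-1}u\cdot\nabla u+\nabla p=\Delta u+\Ra\,\vartheta e_2 .
\]
Its energy balance is $\Pe^2=\Ra\,(\Nu-1)$. If $\Nu\le2$ or $\Pe\le\Pe_0$, then $\Nu$ is bounded by an absolute constant and there is nothing to prove. Otherwise $\Ra\le\Pe^2\le\Ra\,\Nu$, and the first assertion gives
\[
\Nu\le C(\Ra\,\Nu)^{1/3}(\log\Ra)^{-4/3}.
\]
This is the second assertion.
\end{proof}

\section{A Criterion for the Inviscid Limit}\label{timedep}

We use Kato's theorem \cite{kato} in the following form. Let $\bar u$ be a smooth Euler flow on $[0,T]$ in a bounded smooth domain, and let $u^\nu$ be unforced Leray solutions with the no-slip condition and with $u^\nu(0)\to\bar u(0)$ in $L^2$. Then $u^\nu\to\bar u$ in $L^\infty(0,T;L^2)$ if and only if $\nu\av{|\nabla u^\nu|^2}\to0$, and also if and only if $\nu\av{|\nabla u^\nu|^2}_\nu\to0$.

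\begin{proof}[Proof of Theorem \ref{criterion}]
Since $u_0^\nu\in H_0^1$, the solution $u^\nu$ belongs to $L^2(0,T;H^2)\cap H^1(0,T;L^2)$.

Assume (i). Testing \eqref{ns} with $\partial_tu^\nu$ and using $|u^\nu|\le1$ gives
\[
\nu\int_0^T\norm{\partial_tu^\nu}^2dt\le\nu^2\norm{\nabla u_0^\nu}^2+\nu\int_0^T\norm{\nabla u^\nu}^2dt .
\]
The right side tends to zero, by hypothesis and by Kato's theorem. This is (ii).

Since $|\Gamma_{\Lambda\nu}|\le C\Lambda\nu$, the Cauchy--Schwarz inequality shows that (ii) implies (iii).

Assume (iii). By the energy inequality, there is $A>0$ independent of $\nu$ such that $\nu\av{|\nabla u^\nu|^2}\le A$. Fix $\Lambda\ge256$ so large that $\Lambda^{-1/2}\le A/\log\Lambda\le1$. For $\nu\le\delta_0/\Lambda$, Lemma \ref{step} applies with $\delta=\Lambda\nu$. Since $\delta'\ge\nu$, it gives
\[
\nu\av{|\nabla u^\nu|^2}_\nu\le C\Big(\frac A{\log\Lambda}\Big)^{2/3}+C\Lambda^{-1/6}+C\av{|\partial_tu^\nu|}_{\Lambda\nu}.
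\]
We let first $\nu\to0$ and then $\Lambda\to\infty$. The left side therefore tends to zero, and Kato's theorem gives (i).
\end{proof}

\begin{rem}
On the annulus, the solutions of \cite{bsw} which leave a smooth rotational flow are not excluded by our results as limits of Navier--Stokes solutions. However, suppose that one of them is the limit of a bounded sequence of unforced solutions whose data are as in Theorem \ref{criterion}. Then, in some layer of width $O(\nu)$, the mean total variation in time of the velocity is at least of order $1/\nu$ along a subsequence. Whether the Navier--Stokes equations can sustain such oscillations remains open.
\end{rem}

\end{document}
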